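\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\newtheorem{exmp}[thm]{Example}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}

\title{Linear bounds for restrictions of stable bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
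\maketitle

By \cite{meh-ram}, a stable bundle on a projective surface remains stable on
a general curve of large enough degree. Balaji and Koll\'ar \cite{bk} bounded
this degree by a quadratic function of the rank, provided the restrictions are
already known to be semistable, and they expected a linear function to
suffice. We prove, in every characteristic, a linear bound that is within $2$
of the best possible one. We also remove the semistability assumption, at the
cost of a logarithmic factor.

Throughout, $X$ is a normal, projective surface over an algebraically closed
field $k$ of characteristic $p\geq 0$, and $|H|$ is an ample, base point free
linear system whose general members are smooth and meet transversally.
The last condition, which the polygons of \cite{bk} also require, is
automatic if $p=0$ or if $|H|$ is very ample. Stability means slope stability
with respect to $H$.

\begin{say}[Earlier bounds]\label{earlier}
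Let $E$ be a stable reflexive sheaf of rank $r$ on $X$, and let
$C\in|H|$ and $D\in |mH|$ be general.
\begin{enumerate}
\item \cite{fle} If $p=0$, then $E|_D$ is semistable once $m$ passes a bound
of order $r^2(H^2)$.
\item \cite{bog,lan} $E|_D$ is stable once $m$ passes a bound that grows with
the discriminant of $E$. For $p>0$, the semistability bounds of
\cite{hein,lan2} also involve the discriminant.
\item \cite[Thm.2]{bk} If $E|_C$ is semistable, then $E|_D$ is stable for
$m\geq \frac12r^2+4$.
\item \cite[Thm.3]{bk} If $p=0$ and $E|_C$ is polystable, then the holonomy
group is preserved for $m\geq 2r^2+3$.
\end{enumerate}
\end{say}

\begin{thm}\label{thm.1}
Let $E$ be a stable reflexive sheaf of rank $r$ on $X$ whose restriction to a
general member of $|H|$ is semistable. If $m\geq r+2$, then $E|_D$ is stable
for general $D\in|mH|$.
\end{thm}

\begin{thm}\label{thm.2}
Let $E$ be a reflexive sheaf of rank $r$ on $X$ and let $D\in |mH|$ be general.
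\begin{enumerate}
\item If $E$ is semistable and $m\geq r+2$, then $E|_D$ is semistable.
\item If $E$ is stable and $m\geq (r+2)(2\lfloor\log_2r\rfloor+2)$, then
$E|_D$ is stable.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm.3}
Let $k={\mathbb C}$ and let $E$ be a stable reflexive sheaf of rank $r$ on
$X$. In each of the following cases, the restriction of $E$ to a very general
$D\in|mH|$ is stable and has the same holonomy group as $E$.
\begin{enumerate}
\item $m\geq 3$ and $E|_C$ is stable for general $C\in|H|$.
\item $m\geq r+3$ and $E|_C$ is semistable for general $C\in|H|$.
\item $m\geq (r+2)(2\lfloor\log_2r\rfloor+3)$.
\end{enumerate}
\end{thm}

None of these bounds involves $(H^2)$, the Chern classes or the
characteristic. The problem of removing $(H^2)$ from (\ref{earlier}.1) was
raised in \cite{bk}. We say ``very general'' in Theorem \ref{thm.3} because
holonomy groups in a family are constant only in that sense \cite[\S1]{bk08}.

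By Examples \ref{ex.1}--\ref{ex.2}, Theorems \ref{thm.1}, \ref{thm.2}.1 and
\ref{thm.3}.2 fail for $m=r-1$ in every rank $r\geq2$, and Theorem \ref{thm.1}
is sharp for $r=2$. In particular the answer to \cite[Question 4]{bk}, which
asks whether $m\geq4$ always suffices, is no. We do not settle the following.

\begin{ques}\label{ques}
Does Theorem \ref{thm.2}.2 hold for $m\geq r+2$ in every characteristic?
\end{ques}

\subsection*{Proof of the semistability bound}{\ }

As in \cite{fle}, we study the derivative of a destabilizing subbundle as the
curve moves. We show that it vanishes by degenerating the curve to a polygon.
For $p>0$ this gives only an inseparable descent in the direction of the
parameters, as in \cite{lan2}. We therefore reduce to a translation invariant
problem on $\p^2$, where the bundle itself descends under Frobenius.

\begin{say}[Notation]\label{notation}
A general net in $|H|$ gives a finite, generically \'etale morphism
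$\pi:X\to\p^2$. A {\it curve of degree $m$} is the preimage of a plane curve of
degree $m$. General such curves are smooth, meet transversally, and lie in the
open set $X^0$ where $X$ is smooth and $E$ is locally free. Since stability and
semistability are open conditions, it is enough to consider these curves.

Let $S_m=H^0(\p^2,\cO(m))$ and $M_m=\ker\bigl(S_m\otimes\cO\to\cO(m)\bigr)$.
The bundle $M_m(1)$ is globally generated, by the linear syzygies. The
universal curve of degree $m$ is the bundle of lines in $\pi^*M_m$. On each
curve of the family, its relative tangent bundle over $X$ is a quotient of
$\pi^*M_m$. We write $K$ for the function field of $|\cO_{\p^2}(m)|$; the
{\it generic curve} is the member $D\subset X_K$.
\end{say}

\begin{prop}\label{key}
Let $D\subset\p^2_K$ be the generic plane curve of degree $m$. Let $F,Q$ be
semistable bundles on $D$ such that $\mu(F)>\mu(Q)$ and
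$\rank F+\rank Q\leq m-2$. Then $\Hom(M_m\otimes F,Q)=0$.
\end{prop}

It is essential that $F$ and $Q$ are defined over $K$, since over $\bar K$
there are nonzero maps $M_m\to\cO_D(-x)$.
\medskip

Proof. Write $M=M_m$ and suppose that $\phi:M\otimes F\to Q$ is nonzero. Set
$a=\rank F$ and $b=\rank Q$. Replacing $(F,Q)$ by $(Q^*,F^*)$ if necessary, we
may assume that $a\leq b$.

{\it Step 1. A symmetric degeneration.}
Let $K_1$ be the field generated by the coefficients of independent generic
linear forms $\ell_1,\dots,\ell_m$ and of a generic form $g$ of degree $m$.
Set $L_i=(\ell_i=0)$ and fix a large integer $N$ that is invertible in $k$.
The form $\ell_1\cdots\ell_m-\tau^Ng$ embeds $K$ into $K_1(\tau)$.

Let $Y\to\p^2_{K_1}$ be the Kummer cover $y_i^N=\ell_i$, $w^N=g$. That is, over
$(\ell_i\neq0)$ we adjoin the $N$th roots of the $\ell_j/\ell_i$ ($j\neq i$) and
of $g/\ell_i^m$. It has degree $N^m$, and $Y$ is smooth since the branch divisor
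has simple normal crossings. Over $K_1[\tau]_{(\tau)}$ consider the family of
curves on $Y$
$$
\cD=(y_1\cdots y_m=\tau w).
$$
It is a regular surface. Its closed fiber is the nodal curve $Z=\sum Z_i$,
where $Z_i=(y_i=0)$ and $(Z_i\cdot Z_j)=N^{m-2}$ for $i\neq j$. Let $G$ be the
group of covering transformations that fix $y_1\cdots y_m/w$; its order is
$N^{m-1}$. The generic fiber of $\cD$ is a $G$-cover of $D_{K_1(\tau)}$, and
each $Z_i\to L_i$ is a $G$-cover. The symmetric group ${\mathfrak S}_m$ acts
semilinearly on $\cD$ by permuting the indices, and it fixes $K$. Hence the
pull-backs of $F,Q,\phi$ to the generic fiber are
$G\rtimes{\mathfrak S}_m$-equivariant. The pull-backs of $F,Q$ are semistable.

By Langton's theorem \cite[2.B.1]{huy-leh}, they extend to vector bundles
$\cF,\cQ$ on $\cD$ whose restrictions to $Z$ are semistable as pure sheaves.
These extensions can be taken equivariant: we start with an equivariant
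extension, and each step of Langton's procedure is the elementary
transformation along the maximal destabilizing subsheaf.

There are $\nu=(m-1)N^{m-2}$ nodes on $Z_1$ and, by symmetry,
$\frac1m\chi(\cQ|_Z)=\chi(\cQ|_{Z_1})-\frac12b\nu$. A subbundle of $\cQ|_{Z_1}$,
twisted down at the nodes, is a subsheaf of $\cQ|_Z$, and a quotient of
$\cF|_{Z_1}$ is a quotient of $\cF|_Z$. Thus semistability gives
$$
\mu_{\max}(\cQ|_{Z_1})\leq\tfrac1mN^{m-1}\mu(Q)+\tfrac{\nu}2,\qquad
\mu_{\min}(\cF|_{Z_1})\geq\tfrac1mN^{m-1}\mu(F)-\tfrac{\nu}2 .
$$
Taking $N>m(m-1)/(\mu(F)-\mu(Q))$, we get
$$
\mu_{\max}(\cQ|_{Z_1})<\mu_{\min}(\cF|_{Z_1}).\eqno{(\ref{key}.1)}
$$

{\it Step 2. A map with two small poles.}
Set $x_j=L_1\cap L_j$ for $j\geq2$. Let $M^{(i)}\subset M$ be the sheaf of
sections whose restriction to $L_i$ lies in $\ell_iS_{m-1}\otimes\cO_{L_i}$. The
fiber of $M$ at $x_j$ is $\ell_1S_{m-1}+\ell_jS_{m-1}$, hence
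$M=M^{(1)}+M^{(j)}$ near $x_j$.

A local section $s$ of $M$ gives a $G$-invariant rational section $\phi(s)$ of
$\cF^*\otimes\cQ$. Over the domain of $s$ it has poles only along $Z$. Let
$\alpha$ (resp.\ $\beta$) be the least order of $\phi(s)$ along $Z_i$, where $s$
runs through the stalk of $M$ (resp.\ $M^{(i)}$) at the generic point of $L_i$.
By symmetry these numbers do not depend on $i$. We claim that
$$
0\leq\epsilon:=(\beta-\alpha)/N<1/(m-1).\eqno{(\ref{key}.2)}
$$
Assume that $\beta>\alpha$, and choose $s\in H^0(M(1))$ such that $\phi(s)$ has
order $\alpha$ along $Z_1$. Near $x_j$ write $s=s_1+s_j$ with
$s_i\in M^{(i)}(1)$. Then $\tau^{-\alpha}\phi(s_1)$ vanishes on $Z_1$, and
$\tau^{-\alpha}\phi(s_j)$ is divisible by $y_j^{\beta-\alpha}$. So
$\tau^{-\alpha}\phi(s)$ gives a nonzero map $\cF|_{Z_1}\to\cQ(1)|_{Z_1}$ that
vanishes to order at least $\beta-\alpha$ at every node. By (\ref{key}.1) we
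have $(\beta-\alpha)\nu<N^{m-1}$, which is (\ref{key}.2).

For $h\in S_{m-1}\otimes K_1$, lift the constant section $\ell_1h$ of $M|_{L_1}$
to a local section $s$ of $M$ and set $\psi_h=\tau^{-\beta}\phi(s)|_{Z_1}$.
Since $\phi(\ell_1M)$ has order at least $\alpha+N>\beta$ along $Z_1$, this does
not depend on the lift, and the linear map $h\mapsto\psi_h$ is nonzero.

The products of all but two of $\ell_2,\dots,\ell_m$ form a basis of the forms
of degree $m-3$, as one sees by evaluating at the points $L_i\cap L_j$. After
renumbering, there is therefore an $h$ divisible by $\ell_4\cdots\ell_m$ such
that $\psi:=\psi_h\neq0$. Near a point $x\in L_1$ we can use the lift
$$
s(z)=\ell_1h-\frac{(\ell_1h)(z)}{f(z)}\,f,\qquad f\in S_m,\ f(x)\neq0 .
$$
It lies in $M^{(j)}$ for $j\neq2,3$. Hence $\psi$ is a $G$-invariant rational
map from $\cF|_{Z_1}$ to $\cQ|_{Z_1}$ that is regular, except for poles of order
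at most $N\epsilon$ over $x_2$ and $x_3$. By (\ref{key}.1), $\epsilon>0$.

{\it Step 3. Absorbing the poles.}
We view $G$-bundles on $Z_1$ as parabolic bundles on $L_1$ \cite{meh-ses}.
Explicitly, let ${\mathbf F},{\mathbf Q}$ be the $K_1(L_1)$-vector spaces of
invariant rational sections of $\cF|_{Z_1},\cQ|_{Z_1}$. For $x\in L_1$ they carry
the valuation $v_x$ given by the order of vanishing over $x$ divided by the
ramification index. Its values modulo ${\mathbb Z}$ are the weights at $x$.
Subspaces and quotients inherit valuations. Their parabolic degree is
$|G|^{-1}$ times the degree of the corresponding bundle on $Z_1$. Thus
$$
c_Q:=\mu_{\max}({\mathbf Q})<c_F:=\mu_{\min}({\mathbf F}).
$$
The map $\psi:{\mathbf F}\to{\mathbf Q}$ lowers $v_{x_2}$ and $v_{x_3}$ by at most
$\epsilon$, and it lowers no other $v_x$.

By symmetry, the weights are the same at all the points $x_j$. Let
$J\subset{\mathbb R}$ be the union of the intervals $[\omega-\epsilon,\omega]$,
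where $\omega$ is a value of $v_{x_j}$ on ${\mathbf F}$. Its measure modulo
${\mathbb Z}$ is some $\lambda$ with $0<\lambda\leq a\epsilon<a/(m-1)$. For
$s\in[0,1]$ let $h_s$ be the continuous function with $h_s(0)=0$ that has slope
$s/\lambda$ on $J$ and slope $(1-s)/(1-\lambda)$ elsewhere. It is nondecreasing,
depends affinely on $s$, and satisfies $h_s(\omega+1)=h_s(\omega)+1$. Moreover
$h_\lambda$ is the identity and $h_0$ is constant on each of the above intervals.

For ${\mathbf s}=(s_2,\dots,s_m)\in[0,1]^{m-1}$ replace each $v_{x_j}$ by
$h_{s_j}\circ v_{x_j}$. This gives new parabolic structures, in which a subspace
or quotient $A$ has degree
$$
\deg_{\mathbf s}A=\deg A+\sum_j\sum_{\omega}\bigl(h_{s_j}(\omega)-\omega\bigr).
$$
Here $\omega$ runs through the weights of $A$ at $x_j$, with multiplicity.

Let $\Sigma_Q$ be the set of those ${\mathbf s}$ for which
$\sum s_j=(m-1)\lambda$ and $\mu_{\max}({\mathbf Q})\leq c_Q$. It is convex,
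invariant under permutations, and contains $(\lambda,\dots,\lambda)$. Apply
(\ref{vertex}) to $d_{\mathbf s}(A)=\deg_{\mathbf s}A-c_Q\dim A$. Its hypotheses
hold by the above formula, because parabolic degree is supermodular and the
numbers $\deg A\in|G|^{-1}{\mathbb Z}$ are bounded above. We get a point of
$\Sigma_Q$ with at most $b$ coordinates in $(0,1)$. Since $\sum s_j<a$, at most
$a-1$ coordinates equal $1$. Thus at least $m-a-b\geq2$ coordinates vanish.
Permuting and averaging, we see that $\Sigma_Q$ contains
$$
{\mathbf s}^*=(0,0,\lambda',\dots,\lambda'),\qquad
\lambda'=\tfrac{m-1}{m-3}\lambda .
$$
The same argument for ${\mathbf F}^*$ shows that
$\mu_{\min}({\mathbf F})\geq c_F$ at ${\mathbf s}^*$. But at ${\mathbf s}^*$ the
map $\psi$ lowers no valuation, so it is a nonzero morphism of parabolic
bundles. Hence $c_F\leq c_Q$, a contradiction. \qed

\medskip

The next lemma is the standard uncrossing argument of combinatorial
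optimization. Recall that $d$ is {\it supermodular} if
$d(A+B)+d(A\cap B)\geq d(A)+d(B)$.

\begin{lem}\label{vertex}
To each subspace $A$ of a $b$-dimensional vector space $V$ attach an affine
function ${\mathbf s}\mapsto d_{\mathbf s}(A)$ on $[0,1]^n$. Assume that every
$d_{\mathbf s}$ is supermodular, $d_{\mathbf s}(0)=0$, $d_{\mathbf s}(V)$ depends
only on $\sum s_j$, and all but finitely many of the distinct functions are
everywhere negative. Then each vertex of the polytope
$$
\Sigma=\bigl\{{\mathbf s}:\ \textstyle\sum s_j=c,\
d_{\mathbf s}(A)\leq0\mbox{ for all }A\bigr\}
$$
has at most $b$ coordinates in $(0,1)$.
\end{lem}

Proof. Let ${\mathbf s}$ be a vertex and $\Phi$ the open face of the cube that
contains it. Call $A$ tight if $d_{\mathbf s}(A)=0$. If $A,B$ are tight, then so
are $A+B$ and $A\cap B$. The affine function $d(A+B)+d(A\cap B)-d(A)-d(B)$ is
nonnegative on the cube and zero at ${\mathbf s}$, hence zero on $\Phi$. By the
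Jordan--H\"older argument, the functions $d(A)|_\Phi$ with $A$ tight are
therefore spanned by those coming from one maximal chain of tight subspaces.
This chain has at most $b-1$ members other than $0$ and $V$. So ${\mathbf s}$ is
cut out in $\Phi$ by $\sum s_j=c$ and at most $b-1$ further equations, and
$\dim\Phi\leq b$. \qed

\begin{defn}\label{pairs}
Let $L'/L$ be a purely transcendental extension and $V$ a finite dimensional
$L$-vector space. A subspace $F\subset V_{L'}$ of dimension $\theta\dim V$ is
{\it balanced} if $\dim(F\cap U_{L'})\leq\theta\dim U$ for every subspace
$U\subset V$. This is semistability of filtered spaces, as in \cite{fal-wus}.
By (\ref{deriv}) it is preserved when $L$ is replaced by $\bar L$.

A {\it pair} $(E,F)$ on $X$ consists of a torsion free sheaf $E$ and a
subbundle $F\subset E|_D$ on the generic curve of degree $m$. The function field
of $D$ is purely transcendental over $k(X)$, so it makes sense to ask whether
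$F$ is balanced at the generic point. Set
$$
\theta=\rank F/\rank E,\qquad \delta(E,F)=\tfrac1m\deg F-\theta\deg E .
$$
The Harder--Narasimhan construction for the ratio $\rank(F\cap U)/\rank U$ gives
a unique filtration $0=U_0\subset\dots\subset U_l=E$ by saturated subsheaves
whose graded pairs $(E_i,F_i)$ are balanced, with $\theta_1>\dots>\theta_l$.
Setting $\theta_{l+1}=0$, we have
$$
\tfrac1m\deg F\leq\sum_i\delta(E_i,F_i)+\sum_i(\theta_i-\theta_{i+1})\deg U_i .
\eqno{(\ref{pairs}.1)}
$$
If $E$ is semistable, then the last sum is at most $\theta\deg E$.
\end{defn}

\begin{prop}\label{core}
If $(E,F)$ is balanced and $\rank E\leq m-2$, then $\delta(E,F)\leq0$.
\end{prop}

Proof. Suppose that $\delta:=\delta(E,F)>0$. Write $r=\rank E$, $a=\rank F$,
$V=k^r$ and $M=M_m$. Fix a line $\ell\subset\p^2$ with complement
${\mathbb A}^2$. Let $P$ be the space of polynomials of degree $\leq m$ in two
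variables without constant term. The maps $M_z\to P$, $f\mapsto f(z+\cdot)$
trivialize $M$ over ${\mathbb A}^2$, compatibly with translations.

Call a pair on $\p^2$ {\it bad} if it is balanced, has $\delta>0$, its sheaf is
trivialized over ${\mathbb A}^2$, and its subbundle is translation invariant. We
construct a bad pair of rank $r$, and then show that there is none of rank
$\leq m-2$.

{\it Step 1. Rescaling at a general point.}
The Pl\"ucker coordinates of $F$ give a section $\sigma$ of
${\mathcal L}^{-1}\otimes\bigwedge^aE\otimes S^d\pi^*M^*$ over $X^0$, for some
$d$ and some line bundle ${\mathcal L}$ of degree $\frac1m\deg F$.

Let $Z\subset W:=\bigwedge^aV\otimes S^dP^*$ be the closed cone of polynomial
maps with decomposable values. The Hilbert--Mumford weights of a nonzero element
of $Z$ are those of its generic value. Hence it is $SL(V)$-semistable iff the
subspace it defines is balanced; see \cite[\S4.4]{git}. Choose $n$ divisible by
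$r$ such that the invariants of degree $n$ cut out the null cone of $W$. They
define a $GL(P)$-equivariant map $I:W\to R$ to a representation $R$ of $GL(P)$.
Since $W/\!/SL(V)\to R$ is finite, $I(Z)$ is a closed cone. Let $R(M)$ be the
bundle associated to $M$ and $R$.

Then $I(\sigma)$ is a nonzero section of $\pi^*R(M)$ twisted by
${\mathcal L}^{-n}\otimes(\det E)^{n\theta}$, a line bundle of degree $-n\delta$.
Its norm under $\pi$ is a nonzero section of $S^eR(M)\otimes\cO(-n\delta)$, where
$e=\deg\pi$. We regard it as a section $J$ of $S^eR(M)$ that vanishes along
$\ell$. Over ${\mathbb A}^2$ it is a polynomial map $J:{\mathbb A}^2\to S^eR$.

The homotheties centered at the origin act on such sections by
$J(z)\mapsto\rho(s)J(sz)$, where $\rho$ comes from the grading of $P$ by degree.
Write $J=\sum J_w$ according to the weights of $\rho$, and let $w_0$ be the least
weight that occurs. Choose the origin to be general, so that $J_{w_0}(0)\neq0$.
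For the action on sections, the component of $J$ of weight $w_0$ is the constant
map $J_{w_0}(0)$. Thus this constant map is also a section that vanishes along
$\ell$.

Up to a scalar, $J(0)$ is the product of the $I(\sigma(x))$ for
$x\in\pi^{-1}(0)$, so $J_{w_0}(0)$ is the product of their lowest weight parts.
View each of these parts as a constant, hence rational, section of $R(M)$.
Their orders along $\ell$ add up to a positive number, so one of them, say
$\iota$, has positive order. As $I(Z)$ is a closed $\rho$-invariant cone,
$\iota=I(\sigma_0)$ for some $\sigma_0\in Z$. This $\sigma_0$ defines a balanced,
translation invariant subspace $F_0$.

{\it Step 2. The lattice at infinity.}
Let $O$ be the local ring of $\p^2$ at the generic point of $\ell$, and let $u,t$
be affine coordinates with $\ell=(t=0)$. An $O$-lattice
$\Lambda\subset V\otimes k(\p^2)$ extends $V\otimes\cO_{{\mathbb A}^2}$ to a vector
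bundle $E_\Lambda$ on $\p^2$. Let $v_\Lambda$ be the order along $\ell$ of
$\sigma_0$, as a rational section of $\bigwedge^aE_\Lambda\otimes S^dM^*$. Since
$\sigma_0$ is regular on ${\mathbb A}^2$,
$$
\delta(E_\Lambda,F_0)\geq\gamma(\Lambda):=v_\Lambda-\theta\deg E_\Lambda .
$$
Writing $t^{-v_\Lambda}\sigma_0$ in local frames of $E_\Lambda$ and $M$, we get
$\sigma'\in Z(O)$ with nonzero reduction modulo $t$, and
$$
\ord_\ell\iota=n\gamma(\Lambda)+\ord_\ell I(\sigma').
$$
So $\gamma$ is bounded above; choose $\Lambda$ that maximizes it. Let $\bar F_0$
be the reduction of $F_0$. Replacing $\Lambda$ by the preimage of a subspace
$B\subset\Lambda/t\Lambda$ changes $\gamma$ by
$\dim(\bar F_0\cap B)-\theta\dim B$. Therefore $\bar F_0$ is balanced and
$\ord_\ell I(\sigma')=0$. Thus $\gamma(\Lambda)>0$ and $(E_\Lambda,F_0)$ is bad.

{\it Step 3. An extremal bad pair.}
Set $\Lambda_0=V\otimes O$. After a twist, the lattice of a bad pair satisfies
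$t^q\Lambda_0\subset\Lambda\subset\Lambda_0$ for some $q\geq1$. If $p>0$ we require
$q$ to be a power of $p$. Note that then $\delta\leq qr$. Choose a bad pair
$(E,F)$ with $E=E_\Lambda$ such that, in this order, $r$ is minimal, $q$ is
minimal, $\delta$ is maximal and $\deg E$ is maximal. If $q=1$, then $\Lambda$ is
the preimage of a subspace $B\subset k(u)^r$. In that case we finally require
that $B$, as a map from $\ell$ to a Grassmannian, has minimal degree.

Among the lattices between $t^q\Lambda_0$ and $\Lambda_0$, our $\Lambda$ is the
largest maximizer of $\delta(E_\Lambda,F)$. Up to a constant this is the function
in (\ref{deriv}), for the module $\Lambda_0/t^q\Lambda_0$ and the local ring $O'$
of $D$ at the point $D\cap\ell$. By uniqueness, $\Lambda$ is translation
invariant. So is the Harder--Narasimhan filtration of $E$, which is therefore
given by subspaces of $V$.

Let $E'$ be one of its factors and $F'\subset E'|_D$ a translation invariant
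subbundle with $\delta(E',F')>0$. The filtration (\ref{pairs}) of this pair is
translation invariant, and by (\ref{pairs}.1) one of its graded pairs is bad.
Since $r$ is minimal, $E'=E$ and $F'$ is balanced.

Thus, if $E$ were not semistable, all its factors would remain semistable on
$D$. Let $\mu_1>\mu_2>\cdots$ be their slopes and $a_i$ the ranks of the
induced pieces of $F$. Since $F$ is balanced, we would get
$\frac1m\deg F\leq\sum a_i\mu_i\leq\theta\deg E$. Hence $E$ is semistable.

Now replace $F$ by the part of the Harder--Narasimhan filtration of $E|_D$ with
slopes $>m\mu(E)$. It is translation invariant and maximizes $\delta(E,\cdot)$,
so it is balanced by the above. The new pair has the same extremal properties.

{\it Step 4. Descent.}
Differentiating $F$ along the fibers of the universal curve over $\p^2$ gives a
map $M\otimes F\to E|_D/F$. It is zero, by (\ref{key}) applied to the
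Harder--Narasimhan factors. Since $F$ is also translation invariant, its affine
coordinates in the Grassmannian of $V$ have zero differential. If $p=0$, they are
constant. This is impossible, as $F$ is balanced and $0<\rank F<r$.

If $p>0$, they are $p$th powers. Thus $F=\Fr^*F'$ at the generic point, where
$\Fr$ is the absolute Frobenius and $F'$ is balanced and translation invariant.
The derivations $\partial_u,\partial_t$ extend to $O'$, and the extensions
preserve $F$.

If $q>1$, both derivations act on $\Lambda_0/t^q\Lambda_0$, so they preserve
$\Lambda$ by (\ref{deriv}). By Cartier descent \cite[5.1]{katz},
$\Lambda=\Fr^*\Lambda'$ with $t^{q/p}\Lambda_0\subset\Lambda'\subset\Lambda_0$.
Since $\delta(E_{\Lambda'},F')=\delta/p>0$, this contradicts the choice of $q$.

If $q=1$, then $\partial_u$ preserves $B$ by (\ref{deriv}), so $B=\Fr^*B'$.
With $\bar F$ the reduction of $F$ in $\Lambda_0$, we have
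$$
\delta(E,F)=\delta(\cO^r,F)+\dim(\bar F\cap B)-\theta\dim B .
$$
Passing to $(B',F')$ divides the first term, which is $\leq0$, by $p$. It leaves
the other terms and $\deg E$ unchanged. By our last requirement, $B$ is constant.
Then $E$ is a semistable sum of line bundles, so $E|_D$ is semistable. This
contradicts $\delta>0$. \qed

\begin{lem}\label{deriv}
Let $O\subset O'$ be fields, or discrete valuation rings with a common
uniformizer. Let $V$ be an $O$-module of finite length, $F\subset V_{O'}$ a
submodule and $\theta\in{\mathbb R}$. On the submodules of $V$, the function
$$
d(B)=\len(F\cap B_{O'})-\theta\len B
$$
has a largest maximizer $B$. If a derivation $\partial$ of $O'$ preserves $O$, acts
on $V$ and preserves $F$, then $\partial B\subset B$. Consequently a balanced
subspace stays balanced over $\bar L$.
\end{lem}

Proof. Since $d$ is supermodular, a sum of maximizers is a maximizer. The
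derivation induces a linear map $B\to V/B$; let $B^-$ be its kernel and $B^+/B$
its image. It embeds $(F\cap B_{O'})/(F\cap B^-_{O'})$ into
$(F\cap B^+_{O'})/(F\cap B_{O'})$. Hence $d(B^+)+d(B^-)\geq2d(B)$, and so
$B^+=B$.

In the setting of (\ref{pairs}), the largest maximizer over $\bar L$ is Galois
invariant, so its field of definition is finite and purely inseparable over $L$.
It is preserved by all $L$-derivations of that field, hence the field is $L$. \qed

\medskip

Theorem \ref{thm.2}.1 is the case $\eta=0$ of the following.

\begin{cor}\label{parab}
Let $E$ be reflexive of rank $r\leq m-2$, let $C\subset X^0$ be a smooth curve and
let $E(-C)\subset E'\subset E$. For $0\leq\eta<1$ define the degree of a saturated
subsheaf $U$, on $X$ or on a curve, by
$\deg_\eta U=(1-\eta)\deg U+\eta\deg(U\cap E')$. If $E$ is semistable for
$\deg_\eta$, then so is its restriction to $D_{\bar K}$.
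\end{cor}

Proof. On $D_{\bar K}$ this is semistability of a parabolic bundle. The maximal
destabilizing subbundle $F$ is unique and has no nonzero parabolic map to its
quotient, so it is defined over $K$. The filtration (\ref{pairs}) depends only on
the generic fibers. Apply (\ref{pairs}.1) and (\ref{core}) to both $E$ and $E'$ to
get
$$
\tfrac1m\deg_\eta F\leq\sum_i(\theta_i-\theta_{i+1})\deg_\eta U_i
\leq\theta\deg_\eta E. \qed
$$

\subsection*{Proof of the stability bounds}{\ }

Following \cite{bk}, we work on reducible curves. We may assume that $r\geq2$.

\begin{say}[Bundles on nodal curves]\label{nodal}
Let $C=\sum C_i\subset X^0$ be a nodal union of smooth curves of degrees $m_i$,
and set $m=\sum m_i$. Let $\cA(C)$ be the category of vector bundles on $C$ that
are semistable of slope $m_i\mu(E)$ on each $C_i$. Morphisms have constant rank.
So $\cA(C)$ is abelian, and taking the fiber at a point $x$ is exact and faithful.
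By \cite[2.12--13]{del-mil}, for each object $V$ there is an algebra
$\cR\subset\End(V_x)$ whose finite dimensional modules correspond to the
subquotients of the objects $V^{\oplus n}$.

Assume that $E|_C\in\cA(C)$. If a subsheaf $F\subset E|_C$ generates subbundles
$F_i\subset E|_{C_i}$ of ranks $a_i$, then
$$
\chi(F)\leq\sum_i\chi(F_i)-\sum_{i<j}\sum_{y\in C_i\cap C_j}\dim(F_{i,y}+F_{j,y})
\leq\sum_ia_im_i\bigl(\mu(E)-\tfrac12H\cdot(K_X+mH)\bigr).
$$
Here we used $\dim(F_{i,y}+F_{j,y})\geq\frac12(a_i+a_j)$. Equality holds
throughout iff $F$ is a subobject. By the properness of Quot schemes, this has two
consequences.
\begin{enumerate}
\item The fibers of the subobjects form a closed subset $\Sub(E|_C)$ of the union
of the Grassmannians of $E_x$. Its formation, and likewise that of $\cR$, commutes
with extensions of algebraically closed fields.
\item If $E|_C$ is a simple object, then $E$ is stable on the general curve of
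degree $m$.
\end{enumerate}
\end{say}

\begin{say}[Proof of Theorem \ref{thm.1}]\label{pf.1}
Let $C_1,\dots,C_m$ be independent generic curves of degree $1$ and $C=\sum C_i$.
For $I\subset[m]=\{1,\dots,m\}$ set $C_I=\sum_{i\in I}C_i$. Let $K_I$ be the
algebraic closure of the field generated by the parameters of the $C_i$, $i\in I$.
We show that $E|_C$ is a simple object over $K_{[m]}$. Assume the contrary, and let
$T\subset E|_C$ be a simple subobject.

The automorphisms of $K_{[m]}/k$ that permute the $C_i$ also permute the
isomorphism classes of the composition factors of $E|_C$. There are at most
$r\leq m-2$ classes. So the stabilizer of $[T]$ maps onto a subgroup of
${\mathfrak S}_m$ of index at most $m-2$. Such a subgroup contains the alternating
group, and is thus transitive on the subsets of any given size. Hence
(\ref{hom}) applies to objects whose classes are fixed by this stabilizer.

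We claim that some closed subset $Y\subset\Sub(E|_C)$, consisting of nonzero proper
subobjects, is an irreducible component of $\Sub(E|_{C-C_i})$ for every $i$.

Suppose first that not every composition factor is isomorphic to $T$. Let $F$ be
the largest subobject all of whose factors are, and set $Q=E|_C/F$. Then
$\Hom(F,Q)=0$. As $m-1\geq r+1$, the same holds on $C-C_i$ by (\ref{hom}.2). So $F$
is an isolated point of the Quot scheme there, and we take $Y=\{F\}$.

Otherwise $E|_C$ has $u\geq2$ factors, all isomorphic to $T$, and $r=tu$ where
$t=\rank T$. By (\ref{hom}.2), $T|_{C_I}$ has only scalar endomorphisms if
$|I|\geq2t$. So the numbers $h_j$ of (\ref{hom}) for the objects $T$ and $E|_C$
satisfy $h_{2t}\leq u$ and $h_m\geq1$. If $h_{m-1}>h_m$, then (\ref{hom}.1) gives
$$
h_{2t}\geq1+m-2t\geq3+t(u-2)>u .
$$
Hence $h_{m-1}=h_m$. Let $Y=\p\Hom(T,E|_C)$; it is thus also the set of all
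subobjects of $E|_{C-C_i}$ isomorphic to $T$. On $C-C_i$, every subobject $T'$ of
rank $t$ has a nonzero map to $T$. Those $T'$ that have a nonzero, noninvertible map
to $T$ form a closed set, which is disjoint from $Y$. Thus $Y$ is open and closed,
proving the claim.

Take $x\in C_1(K_{\{1\}})$. By the claim, $Y$ is defined over $K_{[m]\setminus\{i\}}$
for every $i\geq2$, hence over the intersection $K_{\{1\}}$ of these fields. Replace
$k$ by $K_{\{1\}}$. We obtain a subobject $0\neq F\subsetneq E|_C$ such that
$F|_{C_1}$ is defined over $k$.

We finish with the gluing argument of \cite{bk}. The subobject $F|_{C_2}$ is
determined, also infinitesimally, by its fibers along $C_1\cap C_2$. So it is defined
over the field generated by the parameters of $C_2$. It therefore gives a rational map
from the universal curve of degree $1$ to the Grassmann bundle of $E$. The same map
describes $F|_{C_3}$. Since the two agree on $C_2\cap C_3$, the map is constant on the
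general fiber of the universal curve over $X$. We get a subsheaf of $E$ that restricts
to $F|_{C_2}$, contradicting the stability of $E$. \qed
\end{say}

The commutator count in the next proof is adapted from \cite{kio-sch}.

\begin{lem}\label{hom}
With $C$ as in (\ref{pf.1}), let $F,Q\in\cA(C)$ have ranks $a,b>0$. Assume that
$h_j=\dim\Hom(F|_{C_I},Q|_{C_I})$ depends only on $j=|I|$. Let $2\leq j<m$.
\begin{enumerate}
\item If $h_j=h_{j+1}$, then $h_j=h_m$.
\item If $j\geq a+b+1$, or if $j\geq a+b$ and $h_m>0$, then $h_j=h_m$.
\end{enumerate}
\end{lem}

Proof. (1) A morphism on $C_I$ with $|I|=j$ extends uniquely to each further
component. Let $l,l'\notin I$ be distinct and $i\in I$. The morphism on $C_I-C_i+C_l$
also extends to $C_{l'}$. This extension is the previous one, since they agree where
$C_{l'}$ meets $C_I-C_i$. So the extensions to $C_l$ and $C_{l'}$ agree on
$C_l\cap C_{l'}$.

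(2) Assume that $h_j>h_m$. Then $h_2>\dots>h_{j+1}$ by (1). Work in the fibers at a
point $x\in C_1$. For $2\leq i\leq j$ choose a morphism $\phi_i$ on $C_{[i]}$ that does
not extend to $C_{[i+1]}$. The algebra of $(F\oplus Q)|_{C_{[i+1]}}$ contains an element
$g_i$ with $[g_i,\phi_i]\neq0$, while $[g_i,\phi_l]=0$ for $l>i$. For general
$v\in F_x$ and $\xi\in Q_x^*$, the matrix $\bigl(\xi([g_i,\phi_l]v)\bigr)$ is thus
triangular and invertible.

Now $\xi([g,\phi]v)=\xi(g\phi v)-(\xi\phi)(gv)$ is a linear function of
$(\phi v,\xi\phi)\in Q_x\oplus F_x^*$. So the $j-1$ vectors $(\phi_lv,\xi\phi_l)$ are
independent. They lie in the hyperplane $\{(q,\zeta):\xi(q)=\zeta(v)\}$, hence
$j\leq a+b$. A nonzero morphism on $C$ commutes with every $g_i$, so it gives one more
independent vector. \qed

\begin{say}[Proof of Theorem \ref{thm.2}.2]\label{pf.2}
Set $n=2\lfloor\log_2r\rfloor+2$. Take independent generic curves $D_1,\dots,D_n$ of
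degrees $\geq r+2$ and of total degree $m$. By Theorem \ref{thm.2}.1, $E$ is semistable
on each of them. Let $E_j=E|_{D_1+\dots+D_j}$, considered over the algebraic closure
$K_j$ of the field of parameters of $D_1,\dots,D_j$. Let $\cR_j$ be its algebra at a
point $x\in D_1(K_1)$. We show that $E_n$ is simple.

We claim that, for every subobject $F\subset E_{j+1}$ and every subspace $U\subset E_x$
defined over $K_j$,
$$
\dim(F_x\cap U)\leq\theta\dim U,\qquad\mbox{where }\theta=\rank F/r .
\eqno{(\ref{pf.2}.1)}
$$
It is enough to check this for the largest maximizer $U$ of the difference of the two
sides. The units of $\cR_j$ preserve $F_x$, hence also $U$, and they span $\cR_j$. So
$U$ is the fiber of a subobject $B\subset E_j$. Set
$E'=\ker\bigl(E\to(E_j/B)|_{D_1}\bigr)$. Since $E$ is stable, it is semistable for
$\deg_\eta$ when $0<\eta\ll1$. Apply (\ref{parab}) over $K_j$ to $F|_{D_{j+1}}$. As
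$F\cap B$ has constant rank along $D_1$, the resulting inequality is (\ref{pf.2}.1).

In particular, a proper subobject of $E_{j+1}$ contains no nonzero $K_j$-vector, and a
nonzero subobject lies in no proper $K_j$-subspace.

Let $e\in\cR_j$ be a primitive idempotent, so that $\dim eE_x$ is the multiplicity of
the corresponding composition factor of $E_j$. Applying (\ref{pf.2}.1) to $eE_x$ and to
$(1-e)E_x$ gives $\dim eF_x=\theta\dim eE_x$. By additivity, $eT_x\neq0$ for every
composition factor $T$ of $E_{j+1}$. Let $l_j$ be the length of $E_j$, and $u_j$ the
least multiplicity of its composition factors. We have shown that
$$
u_j\geq l_{j+1}\geq u_{j+1}.
$$

Assume that $l_n\geq2$; then every $l_j\geq2$. Call $j$ {\it slow} if $u_j<2u_{j+1}$. In
this case all composition factors of $E_{j+1}$ are isomorphic to one object $T$. If $e$
is chosen with $\dim eE_x=u_j$, then $\dim eT_x=1$ and $u_j=l_{j+1}=u_{j+1}$. It follows
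that $E_{j+1}$ is not semisimple. Indeed, if $E_{j+1}=T\otimes W$, then every vector of
$eE_x=eT_x\otimes W$ lies in a simple subobject, and $eE_x$ contains nonzero
$K_j$-vectors.

If $j+1$ were slow too, then $l_{j+2}=u_{j+1}=l_{j+1}$. A simple subobject of $E_{j+2}$
would then restrict to a simple subobject of $E_{j+1}$. Its fiber would lie in the fiber
of the socle of $E_{j+1}$, which is a proper $K_{j+1}$-subspace. This is impossible.

So no two consecutive indices are slow, and $u_{j+2}\leq u_j/2$. We conclude that
$$
2\leq l_n\leq u_{n-1}\leq r/2^{\lfloor\log_2r\rfloor}<2,
$$
a contradiction. \qed
\end{say}

\subsection*{Proof of Theorem \ref{thm.3}}{\ }

Let $k={\mathbb C}$, and let $T$ run through those bundles
$E^{\otimes a}\otimes(E^*)^{\otimes b}$ on $X^0$ that have degree $0$. The holonomy group
is reductive, and it is the common stabilizer of the values of their global sections
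\cite[\S\S1--2]{bk08}. So we need to show that, for each $T$, the restriction
$H^0(X^0,T)\to H^0(D,T)$ is bijective for general $D$. It is injective since $T$ is
semistable. By semicontinuity, it is enough to prove surjectivity for one reducible
curve. One more component beyond stability suffices.

\begin{prop}\label{hol}
Let $B$ be a nodal curve as in (\ref{nodal}), of degree $\geq2$, such that $E|_B$ is a
simple object of $\cA(B)$. Assume that $E$ is semistable on the general curve $C$ of
degree $j$. Then $H^0(X^0,T)\to H^0(B+C,T)$ is onto for general $C$.
\end{prop}

Proof. Fix $x\in B$. Tensor products of semistable bundles are semistable. So the direct
sum of the categories (\ref{nodal}) over all slopes is Tannakian \cite[2.11]{del-mil}.
The restrictions of $E$ to $B$ and to $B+C$ give groups $G_0\subset G(C)\subset GL(E_x)$,
and $H^0(B+C,T)=T_x^{G(C)}$. The group $G_0$ acts irreducibly, hence all these groups are
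reductive.

Only countably many reductive subgroups contain $G_0$. Indeed, $GL(E_x)$ has countably
many conjugacy classes of reductive subgroups. For each such subgroup $G'$, the group
$G_0$ has finitely many fixed points on $GL(E_x)/{\mathbb C}^*G'$, since by Schur's lemma
and complete reducibility it fixes no nonzero tangent vector at a fixed point.

For general $C$, the subspace $H^0(B+C,T)\subset T_x$ varies algebraically with $C$. It
takes countably many values, so it is constant. Each of its elements is therefore a
section on $B$ that extends uniquely to every general $C$. These extensions form a
rational section $\sigma$ of the pull-back of $T$ to the universal curve.

Differentiating $\sigma$ along the fibers over $X$ gives a map $\pi^*M_j|_C\to T|_C$. It
vanishes at $B\cap C$, since over $B$ the section does not depend on $C$. But $M_j(1)$ is
globally generated and $T(H-B)|_C$ is semistable of negative slope, so the map is zero.
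Thus $\sigma$ comes from a rational section of $T$. This section is regular along the
general ample curve $C$, hence on $X^0$. \qed

\medskip

In cases (1) and (2) of Theorem \ref{thm.3}, take $j=1$ and let $B$ be a general union of
$m-1$ curves of degree $1$. Then $E|_B$ is simple; this is clear in case (1) and follows
from (\ref{pf.1}) in case (2). In case (3), take $j=r+2$ and let $B$ be a general curve of
the type used in (\ref{pf.2}), of degree $m-j$. Stability of $E|_D$ follows from
(\ref{nodal}.2). \qed

\subsection*{Remarks on the bounds}{\ }

The following examples work in every characteristic. Fix $r\geq2$ and a line
$\ell\subset\p^2$, and set $W=H^0(\ell,\cO(r-1))$.

\begin{exmp}\label{ex.1}
The bundle $E=\ker\bigl(W\otimes\cO_{\p^2}\to\cO_\ell(r-1)\bigr)$ has rank $r$ and degree
$-1$. A saturated subsheaf of degree $\geq0$ would be a constant subbundle of
$W\otimes\cO$. Since $H^0(E)=0$, it follows that $E$ is stable.

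Let $D$ be a general curve of degree $m$. If $m\leq r-1$, then some nonzero element of $W$
vanishes on $D\cap\ell$. So $H^0(E|_D)\neq0$ and $E|_D$ is not semistable. If $m=r$, then
$E|_D\cong\bigoplus_{y\in D\cap\ell}\cO_D(-y)$ is not stable. Thus the bound in Question
\ref{ques} could not be lowered below $r+1$.
\end{exmp}

\begin{exmp}\label{ex.2}
Let $A\cong\cO_\ell(-1)^{r-1}$ be the kernel of $W\otimes\cO_\ell\to\cO_\ell(r-1)$. On a
second line $\ell'$ choose a line subbundle $B\subset W\otimes\cO_{\ell'}$ of degree
$\leq-2$ whose fibers span $W$. Let $E$ be the reflexive sheaf of rational sections of
$W\otimes\cO$ that are regular outside $\ell'$, take values in $A$ along $\ell$, and have at
most a simple pole along $\ell'$ with residue in $B$. It has rank $r$ and degree $0$. A
general line $C$ meets $\ell,\ell'$ at points $y,y'$ with $W=A_y\oplus B_{y'}$. Hence
$E|_C\cong\cO^{r-1}\oplus\cO(y'-y)$ is trivial.

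We check that $E$ is stable. A nonzero proper saturated subsheaf of $E$ corresponds to a
saturated $U\subset W\otimes\cO$ of some degree $-c\leq0$. Let $U_\ell,U_{\ell'}$ be the
subbundles it induces on the two lines; they have degree $\geq-c$. The degree of the subsheaf
of $E$ is $-c-1+i$, where $i$ counts how many of the inclusions $U_\ell\subset A$ and
$B\subset U_{\ell'}$ hold. If $c=0$, then $U$ is constant and $i=0$. If $c=1$, the first
inclusion forces $\rank U=1$, and then the second fails. So the degree is always negative.

As before, $H^0(E|_D)\neq0$ for $m\leq r-1$, so $E|_D$ is not stable. For $r=2$ it is not
stable for $m\leq3$ either, since a curve of genus $\leq1$ carries no stable bundle of rank
$2$ and degree $0$. Thus the best bound in Theorem \ref{thm.1} is one of $r$, $r+1$, $r+2$,
and it is $4$ when $r=2$.
\end{exmp}

\end{document}
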